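\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{mathrsfs}

\title[Liouville's theorem for the semilinear heat equation]{Liouville's theorem and universal estimates for the semilinear heat equation on $RCD^*(K,N)$ metric measure spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\La}{\mathscr{L}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
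We prove that the equation $\partial_tu=\Delta u+u^p$ has no positive entire solution on an $RCD^*(0,N)$ space, and in particular on a complete $N$-manifold of nonnegative Ricci curvature, for every $p$ in the optimal range $1<p<(N+2)/(N-2)_+$. In the same range we obtain a universal local bound and a local Li-Yau estimate under the condition $RCD^*(-K,N)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A central result on the semilinear heat equation
\begin{equation}\label{eq}
\partial_tu=\Delta u+u^p,\qquad p>1,
\end{equation}
is the following Liouville theorem, together with the a priori estimate that comes with it. We write $p_S(N):=\frac{N+2}{N-2}$ for $N>2$ and $p_S(N):=\infty$ for $N\ls2$.

\begin{thm}[Quittner \cite{qui21}, Pol\'a\v{c}ik-Quittner-Souplet \cite{pqs07}]\label{thm-euc}
Let $1<p<p_S(N)$. Then \eqref{eq} has no positive classical solution on $\R^N\times\R$. Moreover, for any domain $\Omega\subset\R^N$, every positive classical solution on $\Omega\times(0,T)$ satisfies
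$$u^{p-1}(x,t)\ls C(N,p)\Big(\frac1t+\frac1{T-t}+\frac1{{\rm dist}^2(x,\partial\Omega)}\Big).$$
\end{thm}

The range of $p$ is optimal, because positive stationary solutions exist for $p\gs p_S(N)$. The stationary case is due to Gidas-Spruck \cite{gs81}. Bidaut-V\'eron \cite{bv98} treated \eqref{eq} for $p<N(N+2)/(N-1)^2$. The estimate was reduced to the Liouville theorem in \cite{pqs07}, and the whole range was reached in \cite{qui21}.

The theorem of Gidas-Spruck holds on every complete manifold with nonnegative Ricci curvature; see \cite{gs81}, and \cite{hsw24,lu26} for recent extensions. Much less is known about its parabolic counterpart. Inequalities of Li-Yau type \cite{ly86} for \eqref{eq} have been found in part of the subcritical range by J. Li \cite{li91}, Castorina-Catino-Mantegazza \cite{ccm23} and Lu \cite{lu23}; see also \cite{cm21} for ancient solutions. For all subcritical $p$, in dimensions at least five, entire solutions that are bounded and monotone in time were excluded in \cite{ccm22}. As far as we know, it has remained open whether Theorem \ref{thm-euc} holds under the sole assumption $Ric\gs0$.

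We answer this question, and we do so for metric measure spaces $(X,d,\mu)$ with the Riemannian curvature-dimension condition $RCD^*(K,N)$. This condition originates in \cite{stu06,lv09,bs10} and was developed in \cite{ags14,gig15,eks15,ams16}. It is satisfied by complete manifolds with $Ric\gs K$ and dimension at most $N$, by weighted manifolds with the corresponding Bakry-\'Emery bound, and by their measured Gromov-Hausdorff limits. We consider \emph{locally weak solutions} of \eqref{eq} on a cylinder $\Omega\times I$, where $\Omega\subset X$ is open and $I=(T_1,T_2)$ with $-\infty\ls T_1<T_2\ls\infty$ (Definition \ref{def-sol}). On a manifold, every classical solution is one of them. No condition is imposed on $\partial\Omega$ or at infinity.

Let us explain why the Euclidean proofs do not apply. Quittner's argument depends on the monotonicity of the Gaussian energy of Giga-Kohn \cite{gk85}. On a manifold such monotonicity requires a bound for the full Hessian of the logarithm of the heat kernel, as in \cite{ham93}, and a lower Ricci bound controls only its trace. Bidaut-V\'eron's argument uses Bochner's formula, multiplied by a power of $u$ and integrated. There the power is dictated by scaling, and this causes the restriction on $p$.

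Our proof has two ingredients. The first comes from the work of Zhang-Zhu \cite{zz16} on the linear heat equation. Put $f=\ln u$. The operator in the Li-Yau computation is
\begin{equation}\label{box}
\Box:=\Delta+2\ip{\nabla f}{\nabla\,\cdot\,}-\partial_t .
\end{equation}
On a non-smooth space it cannot be evaluated at a maximum point. The idea of \cite{zz16} is to absorb the first order term into the measure and to replace the pointwise maximum principle by an integrated one. For \eqref{box} the resulting measure is $u^2\mu$. We observe that integration against this measure is useful even on $\R^N$: it turns an error term $(\partial_tf)^2$, which a pointwise argument cannot absorb, into $(\partial_tu)^2$, which is the dissipation of the ordinary, unweighted energy.

The second ingredient is a quantity for which this is the only error term. Its construction is the main step of the paper.

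\begin{thm}\label{thm-diff}
Let $K\gs0$, $N\in[1,\infty)$ and $1<p<p_S(N)$, and let $(X,d,\mu)$ satisfy $RCD^*(-K,N)$. Let $u$ be a positive locally weak solution of \eqref{eq} on $\Omega\times I$, and put $f=\ln u$. Then there is an explicit smooth function $\Phi$ of $u$ and $|\nabla u|^2$ such that
\begin{equation}\label{phi-size}
C^{-1}\big(|\nabla f|^2+u^{p-1}\big)\ls\Phi\ls C\big(|\nabla f|^2+u^{p-1}\big)
\end{equation}
and, for almost every $t\in I$,
\begin{equation}\label{phi-ineq}
\Box\Phi\gs C^{-1}\Phi^2-C(\partial_tf)^2-4K\Phi
\end{equation}
on $\Omega$ in the sense of distributions. The constant $C$ depends only on $N$ and $p$.
\end{thm}

The function $\Phi$ is given in \eqref{phi}. It is built from the $P$-function associated with the identities of Obata \cite{oba71} and Gidas-Spruck, taken in the fictitious dimension for which $p$ is critical. Powers of the $P$-function have been used as multipliers for elliptic equations in \cite{ou22,cfp24,sw25}. Here we use an exponent that varies slowly with the ratio $|\nabla u|^2/u^{p+1}$.

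With Theorem \ref{thm-diff} at hand, we can follow the scheme of Bidaut-V\'eron in the whole subcritical range. For $(x,t)\in\Omega\times I$ let
$$\Theta(x,t):=\frac1{t-T_1}+\frac1{T_2-t}+\frac1{d^2(x,X\setminus\Omega)}+K,$$
with the conventions $1/\infty=0$ and $d(x,\emptyset)=\infty$. Our main result is the following.

\begin{thm}\label{thm-main}
Let $K\gs0$, $N\in[1,\infty)$ and $1<p<p_S(N)$, and let $(X,d,\mu)$ satisfy $RCD^*(-K,N)$. Then every positive locally weak solution of \eqref{eq} on $\Omega\times I$ satisfies
\begin{equation}\label{main}
u^{p-1}\ls C(N,p)\,\Theta\qquad\text{on }\ \Omega\times I.
\end{equation}
\end{thm}

In particular, on a complete manifold with Ricci curvature bounded below, every positive solution that blows up at a finite time $T$ is bounded near $T$ by a multiple of $(T-t)^{-1/(p-1)}$. Neither the sectional curvature nor the injectivity radius enters the constant. For $K=0$ and $\Omega=X$ we obtain the Liouville theorem.

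\begin{cor}\label{cor-liou}
Let $N\in[1,\infty)$ and $1<p<p_S(N)$. Let $(X,d,\mu)$ satisfy $RCD^*(0,N)$; for example, let $X$ be a complete $N$-dimensional Riemannian manifold with $Ric\gs0$. Then:
\begin{enumerate}
\item[(i)] equation \eqref{eq} has no positive locally weak solution on $X\times\R$;
\item[(ii)] every such solution on $X\times(0,\infty)$ satisfies $u^{p-1}\ls C(N,p)/t$;
\item[(iii)] every such solution on $X\times(-\infty,T)$ satisfies $u^{p-1}\ls C(N,p)/(T-t)$.
\end{enumerate}
\end{cor}

A closed convex subset of $\R^N$ with nonempty interior is an $RCD^*(0,N)$ space. So these results also hold for the Neumann problem on an arbitrary convex domain, up to the boundary and with constants independent of the domain. For $X=\R^N$ we get a new proof of Theorem \ref{thm-euc}. It uses no blow-up argument, and its constant can be computed.

Finally, we combine \eqref{main} with the weighted maximum principle of \cite{zz16} to obtain a local Li-Yau estimate for all subcritical exponents.

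\begin{thm}\label{thm-ly}
Under the assumptions of Theorem \ref{thm-main}, for every $\alpha>1$ the function $f=\ln u$ satisfies
\begin{equation}\label{ly}
|\nabla f|^2+u^{p-1}-\alpha\,\partial_tf\ls C(N,p,\alpha)\,\Theta\qquad\text{almost everywhere on }\ \Omega\times I.
\end{equation}
\end{thm}

For a solution on $X\times(0,\infty)$ with $K=0$, the right-hand side of \eqref{ly} is $C/t$, as for the linear heat equation.

\section{Preliminaries}

Throughout, $(X,d)$ is a complete separable metric space and $\mu$ is a Radon measure with full support. We fix $K\gs0$ and assume that $(X,d,\mu)$ satisfies $RCD^*(-K,N)$.

\subsection{The curvature-dimension condition}$\ $

The condition $RCD^*(-K,N)$ means that the reduced curvature-dimension condition $CD^*(-K,N)$ of \cite{bs10} holds and that the Cheeger energy is a quadratic form. It is equivalent to $RCD(-K,N)$ \cite{cami21,li24}. We only use the consequences collected in this section.

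The condition becomes weaker when $N$ increases, and $p_S(1)=p_S(2)$. Hence \emph{we may and do assume that $N>1$.} Closed balls of $X$ are compact. The Bishop-Gromov inequality \cite{stu06} gives
\begin{equation}\label{bg}
\mu(B_r(x))\ls C(N)\,(r/\rho)^N\mu(B_\rho(x))\qquad\text{if }\ 0<\rho\ls r,\quad Kr^2\ls9 .
\end{equation}
The space also supports a local Poincar\'e inequality \cite{raj12}.

On $X\times\R$ we use the parabolic distance $d_P((x,t),(y,s)):=\max\{d(x,y),|t-s|^{1/2}\}$. Its balls are the cylinders
$$Q_r(z):=B_r(x)\times(t-r^2,t+r^2),\qquad z=(x,t).$$
The measure of $Q_r(z)$ with respect to $d\mu\,dt$ is denoted by $|Q_r(z)|$, and $\iint$ stands for integration with respect to $d\mu\,dt$.

\subsection{Sobolev spaces and the weak Laplacian}$\ $

The Sobolev space $H^1(X)$ is a Hilbert space in which Lipschitz functions with compact support are dense. The pointwise product $\ip{\nabla w_1}{\nabla w_2}$ is local and bilinear, and it obeys the Cauchy-Schwarz inequality and the usual chain and Leibniz rules \cite{gig15}. For an open set $\Omega$, we write $w\in H^1_\loc(\Omega)$ if $\chi w\in H^1(X)$ for every Lipschitz $\chi$ with compact support in $\Omega$. Let $\T(\Omega)$ be the set of functions in $H^1(X)\cap L^\infty(X)$ with compact support in $\Omega$.

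Given $w\in H^1_\loc(\Omega)$ and $H\in L^1_\loc(\Omega)$, we write $\La w\gs H$ if
$$-\int\ip{\nabla w}{\nabla\phi}\,d\mu\gs\int H\phi\,d\mu\qquad\forall\ 0\ls\phi\in\T(\Omega),$$
and $\La w=H$ if equality always holds. It suffices to check this for Lipschitz $\phi$, by density, truncation and dominated convergence.

For space-time functions we use the class $\W(\Omega\times I)$ of all $w\in L^\infty_\loc(\Omega\times I)$ such that
$$\chi w\in L^2\big(I;H^1(X)\big)\cap H^1\big(I;L^2(X)\big)$$
for every Lipschitz $\chi$ with compact support in $\Omega\times I$. This class is stable under products and smooth compositions. The symbols $\nabla$ and $\La$ refer to the space variable, and we write $w_t=\partial_tw$. Relations involving $\La$ are understood to hold for almost every $t$.

\subsection{The local Bochner formula and other known estimates}$\ $

The first lemma follows from \cite[Lemma 3.1]{mn19} by rescaling and multiplying by a cut-off function of $t$.

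\begin{lem}\label{lem-cut}
If $Kr^2\ls1$ and $z\in X\times\R$, there is a Lipschitz function $\zeta:X\times\R\to[0,1]$ with compact support in $Q_{2r}(z)$ such that $\zeta=1$ on $Q_r(z)$, $\La\zeta$ is a bounded function, and
$$r|\nabla\zeta|+r^2|\La\zeta|+r^2|\zeta_t|\ls C(N).$$
\end{lem}

\begin{lem}[\cite{jia14,jky14}; see {\cite[Lemma 3.4]{zz16}}]\label{lem-lip}
If $w\in H^1(B_R)\cap L^\infty(B_R)$ and $\La w=b\in L^\infty(B_R)$, then
$$\big\||\nabla w|\big\|_{L^\infty(B_{R/2})}\ls C(N,K,R)\big(\|w\|_{L^\infty(B_R)}+\|b\|_{L^\infty(B_R)}\big).$$
\end{lem}

We need the local Bochner formula with the improvement of Bakry-Qian \cite{bq00}.

\begin{lem}[{\cite[Theorem 3.5 and Corollary 3.6]{zz16}}]\label{lem-boch}
Let $w\in H^1_\loc(\Omega)$ satisfy $\La w=b$ with $b\in H^1_\loc(\Omega)\cap L^\infty_\loc(\Omega)$. Then $s:=|\nabla w|^2\in H^1_\loc(\Omega)\cap L^\infty_\loc(\Omega)$. Put
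$$h:=\frac{\ip{\nabla w}{\nabla s}}{2s}\ \ \text{on }\{s>0\},\qquad h:=\frac bN\ \ \text{on }\{s=0\}.$$
Then $h\in L^2_\loc(\Omega)$ and
\begin{equation}\label{boch}
\tfrac12\La s\gs h^2+\frac{(b-h)^2}{N-1}+\ip{\nabla w}{\nabla b}-Ks .
\end{equation}
\end{lem}

In \cite{zz16} it is shown that $\La s$ is a Radon measure with nonnegative singular part, and its density is bounded from below. That bound becomes \eqref{boch} through the identity
\begin{equation}\label{quad}
h^2+\frac{(b-h)^2}{N-1}=\frac{b^2}N+\frac N{N-1}\Big(h-\frac bN\Big)^2 .
\end{equation}
Since the density is locally integrable, so is $h^2$.

Lastly, the doubling and Poincar\'e inequalities imply the mean value inequality for subsolutions of the heat equation.

\begin{lem}[{\cite[Theorem 2.1]{stu95}}]\label{lem-mv}
Let $Kr^2\ls1$, and let $0\ls w\in\W(Q_r(z))$ satisfy $\La w\gs w_t$. Then
$$\operatorname*{ess\,sup}_{Q_{r/2}(z)}w^2\ls\frac{C(N)}{|Q_r(z)|}\iint_{Q_r(z)}w^2 .$$
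\end{lem}

\section{Locally weak solutions and the weighted heat operator}

\begin{defn}\label{def-sol}
A \emph{positive locally weak solution} of \eqref{eq} on $\Omega\times I$ is a continuous function $u>0$ in $\W(\Omega\times I)$ such that $\La u=u_t-u^p$ on $\Omega$ for almost every $t\in I$.
\end{defn}

Fix such a solution, put $f=\ln u$, and abbreviate $\W=\W(\Omega\times I)$. For $w\in\W$ and a function $H$ with $H(\cdot,t)\in L^1_\loc(\Omega)$ for almost every $t$, the notation $\Box w\gs H$ means $\La w\gs H-2\ip{\nabla f}{\nabla w}+w_t$. Replacing the test function $\phi$ by $u^2\phi$, we see that this is equivalent to the following: for almost every $t$,
\begin{equation}\label{weak}
-\int\big(\ip{\nabla w}{\nabla\phi}+w_t\,\phi\big)\,u^2d\mu\gs\int H\phi\,u^2d\mu\qquad\forall\ 0\ls\phi\in\T(\Omega).
\end{equation}
This is the weighted formulation of \cite[\S4]{zz16}, with weight $e^{2f}$. It has the following chain rule.

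\begin{lem}\label{lem-chain}
Let $w=(w_1,\dots,w_m)$ with $w_i\in\W$ and $\Box w_i\gs H_i$. Let $\Psi$ be smooth on an open set $U\subset\R^m$, and suppose that locally $w$ takes its values in compact subsets of $U$. Assume for each $i$ that either $\partial_i\Psi(w)\gs0$ or $\Box w_i=H_i$. Then
$$\Box\Psi(w)\gs\sum_i\partial_i\Psi(w)H_i+\sum_{i,j}\partial_i\partial_j\Psi(w)\ip{\nabla w_i}{\nabla w_j}.$$
Equality holds if $\Box w_i=H_i$ for all $i$. The same statements hold for $\La-\partial_t$ in place of $\Box$.
\end{lem}

\begin{proof}
Apply \eqref{weak} to $w_i$ with the test function $\partial_i\Psi(w)\phi$, expand its gradient, and sum over $i$. For $\La-\partial_t$, omit the weight $u^2$.
\end{proof}

To apply Bochner's formula at almost every time, we need some regularity of $u_t$. As in \cite[\S5]{zz16}, we use Steklov averages.

\begin{lem}\label{lem-reg}
We have $u_t\in\W$ and $|\nabla u|^2\in\W$, with $\partial_t|\nabla u|^2=2\ip{\nabla u}{\nabla u_t}$. Moreover,
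\begin{equation}\label{eq-ft}
\Box f_t=-(p-1)u^{p-1}f_t .
\end{equation}
\end{lem}

\begin{proof}
We work in a relatively compact subcylinder, and $\chi$ denotes a Lipschitz cut-off function supported in it. In this proof the constants may depend on $u$, on the subcylinder and on $\chi$, but not on the small number $\tau>0$.

The function $w^\tau:=(u(\cdot,\cdot+\tau)-u)/\tau$ is a Steklov average of $u_t$, so $w^\tau\to u_t$ in $L^2_\loc$. It satisfies
\begin{equation}\label{eq-tau}
\La w^\tau-\partial_tw^\tau=-V^\tau w^\tau,\qquad V^\tau:=p\int_0^1(u+\lambda\tau w^\tau)^{p-1}d\lambda\in[0,C].
\end{equation}
By Lemma \ref{lem-chain}, $e^{-Ct}\sqrt{1+(w^\tau)^2}$ is a subsolution of the heat equation. By Lemma \ref{lem-mv}, the functions $w^\tau$ are locally bounded, uniformly in $\tau$. Testing \eqref{eq-tau} with $\chi^2w^\tau$ and integrating in time, we see that $|\nabla w^\tau|$ is bounded in $L^2_\loc$. Thus $u_t$ is locally bounded and $\chi u\in H^1(I;H^1(X))$. This gives the formula for $\partial_t|\nabla u|^2$.

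It also shows that $\chi^2\partial_tw^\tau$ is an admissible test function in \eqref{eq-tau}. With this choice we get
$$\iint\chi^2(\partial_tw^\tau)^2\ls C\iint_{{\rm supp}\,\chi}\big(|\nabla w^\tau|^2+(w^\tau)^2\big)\ls C.$$
Letting $\tau\to0$, we conclude that $u_t\in\W$ and $\La u_t-u_{tt}=-pu^{p-1}u_t$. Now test this equation with $u\phi$, test the equation of $u$ with $u_t\phi$, and subtract. Since $u^2\nabla f_t=u\nabla u_t-u_t\nabla u$ and $u^2f_{tt}=uu_{tt}-u_t^2$, the result is \eqref{eq-ft} in the form \eqref{weak}.

It remains to consider $|\nabla u|^2$. The function $\La u=u_t-u^p$ is locally bounded in space-time, hence so is $|\nabla u|$ by Lemma \ref{lem-lip}. It follows that $\partial_t|\nabla u|^2\in L^2_\loc$. For almost every $t$, Lemma \ref{lem-boch} gives $|\nabla u|^2\in H^1_\loc$ and $\La|\nabla u|^2\gs-C(1+|\nabla u_t|)$. Testing with $\chi^2|\nabla u|^2$ and integrating in time, we obtain
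$$\iint\chi^2\big|\nabla|\nabla u|^2\big|^2\ls C\iint_{{\rm supp}\,\chi}(1+|\nabla u_t|)<\infty .$$
Hence $|\nabla u|^2\in\W$.
\end{proof}

\section{The differential inequality}

In this section we prove Theorem \ref{thm-diff}. From now on $1<p<p_S(N)$, and $c,C$ denote positive constants that depend only on $N$ and $p$ and may change from line to line.

\subsection{The $P$-function}$\ $

Define $n$ by $p=\frac{n+2}{n-2}$, that is,
\begin{equation}\label{n}
n:=\frac{2(p+1)}{p-1}.
\end{equation}
Then $n>2$, and the assumption $p<p_S(N)$ says exactly that $n>N$. We introduce
$$v:=\frac{\sqrt{n(n-2)}}2\,u^{-\frac2{n-2}},\qquad s:=|\nabla v|^2,\qquad y:=1+s,\qquad P:=\frac{y}{2v}.$$
By Lemma \ref{lem-reg}, these functions and $v_t$ belong to $\W$. We have
\begin{equation}\label{dict}
2\nabla f=-(n-2)\frac{\nabla v}v,\qquad 2f_t=-(n-2)\frac{v_t}v,\qquad u^{p-1}=\frac{n(n-2)}{4v^2},
\end{equation}
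and by the chain rule the equation \eqref{eq} becomes
\begin{equation}\label{eq-v}
\La v=v_t+nP .
\end{equation}
In particular, Lemma \ref{lem-boch} applies to $v(\cdot,t)$ for almost every $t$. Let $h$ be the function defined there for $w=v$, so that $\ip{\nabla v}{\nabla s}=2hs$, and define $\xi$ by
$$h=(1+\xi)P.$$
Since $v\nabla P=\frac12\nabla s-P\nabla v$, we have
\begin{equation}\label{gradP}
\ip{\nabla P}{\nabla v}=\frac{(h-P)s}v=\frac{\xi Ps}v .
\end{equation}

\begin{lem}\label{lem-P}
There is $\eps=\eps(N,p)\in(0,1]$ such that
\begin{equation}\label{boxP}
\Box P\gs\frac{Py}{v^2}\Big[\frac2n\xi^2+\frac\eps2\big(1+(1+\xi)^2\big)\Big]-\frac{Cv_t^2+Ks}{v}.
\end{equation}
Moreover, the function $\omega:=1/v$ satisfies
\begin{equation}\label{boxw}
\Box\omega=\frac n2\,(s-1)\,\frac{\omega}{v^2}.
\end{equation}
\end{lem}

\begin{proof}
From \eqref{dict} and \eqref{eq-v} we get
$$\Box v=nP-(n-2)\frac sv .$$
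Hence $\Box\omega=-v^{-2}\Box v+2sv^{-3}=\frac n2(s-1)v^{-3}$, which is \eqref{boxw}.

Write $B(b,h):=h^2+(b-h)^2/(N-1)$, and let $B:=B(nP+v_t,h)$. We apply \eqref{boch} to $v$ and use $2\ip{\nabla v}{\nabla v_t}=s_t$ and \eqref{gradP}. This gives
$$\tfrac12\Box s\gs B-Ks+n\frac{(h-P)s}v-(n-2)\frac{hs}v .$$
By Lemma \ref{lem-chain}, applied to $P=(1+s)/(2v)$,
\begin{align*}
v\,\Box P\gs\ &B-Ks+n\frac{(h-P)s}v-(n-2)\frac{hs}v\\
&-P\Big(nP-(n-2)\frac sv\Big)-\frac{2hs}v+\frac{2Ps}v .
\end{align*}
The terms containing $s/v$ cancel, and therefore
\begin{equation}\label{boxP0}
v\,\Box P\gs B-nP^2-Ks .
\end{equation}

The identity \eqref{quad} with $n$ in place of $N$ reads
$$h^2+\frac{(nP-h)^2}{n-1}=nP^2+\frac n{n-1}(h-P)^2.$$
Consequently,
\begin{align*}
&B(nP,h)-nP^2-\frac4n(h-P)^2\\
&\qquad=\frac{n-N}{(N-1)(n-1)}(nP-h)^2+\frac{(n-2)^2}{n(n-1)}(h-P)^2 .
\end{align*}
Because $n>\max\{N,2\}$, the right-hand side is a positive definite quadratic form in $(P,h)$. Choose $\eps\in(0,1]$ so that it is at least $2\eps(P^2+h^2)$. By Young's inequality,
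$$B\gs B(nP,h)-\frac{2|v_t|\,|nP-h|}{N-1}\gs B(nP,h)-\eps(P^2+h^2)-Cv_t^2 .$$
Inserting these two bounds into \eqref{boxP0}, we get
$$v\,\Box P\gs P^2\Big[\frac4n\xi^2+\eps\big(1+(1+\xi)^2\big)\Big]-Cv_t^2-Ks .$$
Since $P/v=y/(2v^2)$, this is \eqref{boxP}.
\end{proof}

\subsection{A variable power of the $P$-function}$\ $

By \eqref{dict}, the quantity $|\nabla f|^2+u^{p-1}$ is comparable to $y/v^2=2P\omega$. The product $P\omega$ thus has the size required in \eqref{phi-size}, but \eqref{boxw} has the wrong sign where $s$ is small. The square $P^2$ has the same scaling and does not involve \eqref{boxw}, but it is too large where $s$ is large. We pass slowly from $P^2$ to a multiple of $P\omega$ as $s$ increases. With $\eps$ from Lemma \ref{lem-P}, let
\begin{equation}\label{phi}
\Phi:=\frac{P^2}{(1+\delta y^\eps)^{1/\eps}},\qquad\delta:=\frac\eps{2n}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-diff}]
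Clearly $\Phi\in\W$. Since $y\gs1$,
\begin{equation}\label{size}
(1+\delta)^{-1/\eps}\frac y{4v^2}\ls\Phi\ls\delta^{-1/\eps}\frac y{4v^2}.
\end{equation}
Together with \eqref{dict}, this proves \eqref{phi-size}.

As $y=2P/\omega$, we may regard $\Phi$ as a smooth function of $(P,\omega)\in(0,\infty)^2$. Put
$$\theta:=\frac{\delta y^\eps}{1+\delta y^\eps}\in(0,1),\qquad\gamma:=y\,\frac{d\theta}{dy}=\eps\,\theta(1-\theta).$$
Differentiation gives $P\Phi_P=(2-\theta)\Phi$ and $\omega\Phi_\omega=\theta\Phi$, and then
\begin{align*}
P^2\Phi_{PP}&=\big[(2-\theta)(1-\theta)-\gamma\big]\Phi,\\
P\omega\,\Phi_{P\omega}&=\big[\theta(2-\theta)+\gamma\big]\Phi,\\
\omega^2\Phi_{\omega\omega}&=-\big[\theta(1-\theta)+\gamma\big]\Phi .
\end{align*}
Note that $\Phi_P>0$, and that $\Phi_{PP}\gs0$ because $\eps\theta\ls1\ls2-\theta$. By \eqref{gradP} and the Cauchy-Schwarz inequality,
$$\frac{|\nabla P|^2}{P^2}\gs\frac{\xi^2s}{v^2},\qquad\frac{\ip{\nabla P}{\nabla\omega}}{P\omega}=-\frac{\xi s}{v^2},\qquad\frac{|\nabla\omega|^2}{\omega^2}=\frac s{v^2}.$$
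We now combine Lemma \ref{lem-chain} with Lemma \ref{lem-P}. Using $\Phi_P/v\ls4\Phi/y$ for the error term, we obtain
\begin{equation}\label{boxphi}
\Box\Phi\gs\frac\Phi{v^2}\,\Sigma-\frac{4\Phi}y\,\big(Cv_t^2+Ks\big),
\end{equation}
where
\begin{align*}
\Sigma:=\ &(2-\theta)\,y\Big[\frac2n\xi^2+\frac\eps2\big(1+(1+\xi)^2\big)\Big]+\frac n2\,\theta\,(s-1)\\
&+s\Big[(2-\theta)(1-\theta)\xi^2-2\theta(2-\theta)\xi-\theta(1-\theta)-\gamma(1+\xi)^2\Big].
\end{align*}

We claim that $\Sigma\gs\eps y/4$. Since $y\gs s$ and $2-\theta\gs1$,
\begin{equation}\label{sigma}
\Sigma\gs sD+\Big(\frac{\eps y}2-\gamma s\Big)(1+\xi)^2+\Big(\frac{\eps y}2-\frac{n\theta}2\Big),
\end{equation}
where
$$D:=(2-\theta)\Big(\frac2n+1-\theta\Big)\xi^2-2\theta(2-\theta)\,\xi+\theta\Big(\frac n2-1+\theta\Big).$$
The quadratic polynomial $D$ in $\xi$ has a positive leading coefficient. Its discriminant is nonpositive, because $n>2$ implies
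$$\Big(\frac2n+1-\theta\Big)\Big(\frac n2-1+\theta\Big)-\theta(2-\theta)=(1-\theta)\Big(\frac n2-\frac2n\Big)\gs0 .$$
Hence $D\gs0$. The second term in \eqref{sigma} is nonnegative since $\gamma\ls\eps/4$. Finally, $\theta\ls\delta y^\eps\ls\delta y$, so $n\theta/2\ls\eps y/4$ by the choice of $\delta$. This proves the claim.

By \eqref{size} we have $y/v^2\gs c\,\Phi$ and $\Phi/y\ls C/v^2$. Thus \eqref{boxphi} yields
$$\Box\Phi\gs c\,\Phi^2-C\,\frac{v_t^2}{v^2}-4K\Phi ,$$
which is \eqref{phi-ineq} in view of \eqref{dict}.
\end{proof}

\section{The universal estimate and Liouville's theorem}

This section contains the proofs of Theorem \ref{thm-main} and Corollary \ref{cor-liou}. We first integrate \eqref{phi-ineq} against the measure $u^2\mu$. By \eqref{n},
$$k:=\frac{4p}{p-1}=n+2>4 .$$

\begin{prop}\label{prop-int}
Let $Kr^2\ls1$, and let $u$ be a positive locally weak solution of \eqref{eq} on $Q_{2r}(z_0)$. Then
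\begin{equation}\label{int}
\iint_{Q_r(z_0)}u^{2p}\ls C\,r^{-n-2}\,|Q_{2r}(z_0)| .
\end{equation}
\end{prop}

\begin{proof}
Let $\zeta$ be given by Lemma \ref{lem-cut}, and put $\psi:=\zeta^k$. Then
\begin{equation}\label{psi}
|\nabla\psi|\ls\frac Cr\,\zeta^{k-1},\qquad|\La\psi|+|\psi_t|\ls\frac C{r^2}\,\zeta^{k-2}.
\end{equation}
The integrals
$$J:=\iint u^2\Phi^2\zeta^k,\qquad E:=\iint u^2\Phi\,\zeta^{k-2}$$
are finite, because $u$ and $\Phi$ are locally bounded.

We write \eqref{phi-ineq} in the form \eqref{weak}, take $\phi=\psi(\cdot,t)$, and integrate in time. Integration by parts in space and in time gives
$$-\iint u^2\big(\ip{\nabla\Phi}{\nabla\psi}+\Phi_t\psi\big)=\iint u^2\Phi\,\big(\La\psi+2\ip{\nabla f}{\nabla\psi}+\psi_t+2f_t\psi\big).$$
We have $u^2f_t^2=u_t^2$, $|\nabla f|\ls C\Phi^{1/2}$ and $K\ls r^{-2}$. Hence, by \eqref{psi},
$$cJ\ls C\iint u_t^2\psi+2\iint u^2\Phi\,|f_t|\,\psi+\frac Cr\iint u^2\Phi^{3/2}\zeta^{k-1}+\frac C{r^2}E .$$
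By the Cauchy-Schwarz inequality, the second term on the right is at most $2J^{1/2}(\iint u_t^2\psi)^{1/2}$, and the third is at most $Cr^{-1}J^{1/2}E^{1/2}$. Therefore
\begin{equation}\label{J1}
J\ls C\iint u_t^2\psi+\frac C{r^2}E .
\end{equation}

Next we use the energy identity. By Lemma \ref{lem-reg} we may test \eqref{eq} with $u_t\psi$, and we get
$$\iint u_t^2\psi=\iint\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)\psi_t-\iint u_t\ip{\nabla u}{\nabla\psi}.$$
By \eqref{psi}, the last term is bounded by $\frac12\iint u_t^2\psi+Cr^{-2}\iint|\nabla u|^2\zeta^{k-2}$. Since $|\nabla u|^2+u^{p+1}\ls Cu^2\Phi$ by \eqref{phi-size}, it follows that
\begin{equation}\label{J2}
\iint u_t^2\psi\ls\frac C{r^2}E .
\end{equation}

From \eqref{J1}, \eqref{J2} and $E^2\ls J\iint u^2\zeta^{k-4}$, we obtain
$$J\ls\frac C{r^4}\iint u^2\zeta^{k-4}.$$
Now $k-4=k/p$, and $u^{2p}\ls Cu^2\Phi^2$ by \eqref{phi-size}. So H\"older's inequality gives
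$$J\ls Cr^{-4}J^{1/p}\,|Q_{2r}(z_0)|^{1-1/p}.$$
Hence $J\ls Cr^{-k}|Q_{2r}(z_0)|$, and \eqref{int} follows.
\end{proof}

The exponent $n+2$ in \eqref{int} exceeds the parabolic dimension $N+2$. This allows us to pass to a pointwise bound, by a standard choice of an almost maximal point (compare the doubling lemma used in \cite{pqs07}).

\begin{prop}\label{prop-pt}
Under the assumptions of Proposition \ref{prop-int}, we have $u^{p-1}(z_0)\ls Cr^{-2}$.
\end{prop}

\begin{proof}
Put $M:=u^{(p-1)/2}$. The continuous function $\big(r-d_P(z,z_0)\big)M(z)$ attains its maximum $\Lambda$ on the compact set $\{d_P(\cdot,z_0)\ls r\}$ at some point $z_1=(x_1,t_1)$. Since $rM(z_0)\ls\Lambda$, it suffices to bound $\Lambda$, and we may assume that $\Lambda>2$.

Let $\rho:=1/M(z_1)$. Then $r-d_P(z_1,z_0)=\Lambda\rho>2\rho$. Thus $Q_\rho(z_1)\subset Q_r(z_0)$, and on $Q_\rho(z_1)$ we have $r-d_P(\cdot,z_0)\gs\Lambda\rho/2$. By the maximality of $\Lambda$, this implies $M\ls2/\rho$ on $Q_\rho(z_1)$. So $e^{-4(t-t_1)/\rho^2}u$ is a subsolution of the heat equation there. By Lemma \ref{lem-mv}, the continuity of $u$, Jensen's inequality and \eqref{int},
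$$\rho^{-n-2}=u^{2p}(z_1)\ls\frac C{|Q_\rho(z_1)|}\iint_{Q_\rho(z_1)}u^{2p}\ls C\,r^{-n-2}\,\frac{|Q_{2r}(z_0)|}{|Q_\rho(z_1)|}.$$
Since $Q_{2r}(z_0)\subset Q_{3r}(z_1)$, the last quotient is at most $C(r/\rho)^{N+2}$ by \eqref{bg}. We conclude that $(r/\rho)^{n-N}\ls C$. As $n>N$, we get $\Lambda\ls r/\rho\ls C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $z_0\in\Omega\times I$, and let $r>0$ be any number with $4r^2\Theta(z_0)\ls1$. Then $Q_{2r}(z_0)\subset\Omega\times I$ and $Kr^2\ls1$, so $u^{p-1}(z_0)\ls Cr^{-2}$ by Proposition \ref{prop-pt}. Taking the infimum over all such $r$ gives \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-liou}]
Apply Theorem \ref{thm-main} with $K=0$ and $\Omega=X$. In the three cases, $\Theta$ equals $0$, $1/t$ and $1/(T-t)$, respectively. In the first case \eqref{main} contradicts $u>0$.
\end{proof}

\begin{rem}
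The term $K$ in \eqref{main} is necessary. For $1<p<p_S(N)$ there are positive stationary solutions on the $N$-dimensional hyperbolic space \cite{ms08}, and after rescaling the supremum of $u^{p-1}$ is proportional to $K$. The rate in Corollary \ref{cor-liou}(iii) is attained by $u^{p-1}=\big((p-1)(T-t)\big)^{-1}$. On $\R^N$, Theorem \ref{thm-euc} and the work of Merle-Zaag \cite{mz98} show that all positive ancient solutions are of this form. We do not know whether this is true on every $RCD^*(0,N)$ space.
\end{rem}

\section{A local Li-Yau estimate}

We now prove Theorem \ref{thm-ly}. Once the potential $u^{p-1}$ is under control, the computation is that of Li-Yau \cite{ly86}, and the maximum principle is the one of \cite[\S4]{zz16}. We include the details. In this section the constants may also depend on $\alpha$.

\begin{proof}[Proof of Theorem \ref{thm-ly}]
By Corollary \ref{cor-liou}(i) we may assume that $\Theta>0$. Fix $z_0\in\Omega\times I$, and define $r$ by $16r^2\Theta(z_0)=1$. Then $Q_{4r}(z_0)\subset\Omega\times I$ and $Kr^2\ls1$. By Proposition \ref{prop-pt},
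\begin{equation}\label{abound}
a:=u^{p-1}\ls Cr^{-2}\qquad\text{on }\ Q_{2r}(z_0).
\end{equation}
Put $g:=|\nabla f|^2$ and $F:=g-\alpha f_t$. Both belong to $\W$ by Lemma \ref{lem-reg}. We will show that $F\ls Cr^{-2}$ almost everywhere on $Q_r(z_0)$. This is enough, since $\Theta\gs c\,r^{-2}$ on $Q_r(z_0)$, and countably many such cylinders cover $\Omega\times I$.

We have $\La f=f_t-g-a$ and $\ip{\nabla f}{\nabla a}=(p-1)ag$. Lemma \ref{lem-boch} and \eqref{quad} give
$$\Box g\gs\frac2N(g+a-f_t)^2-2(p-1)ag-2Kg .$$
Combining this with \eqref{eq-ft}, and writing $S:=F+g$, we get
$$\Box F\gs H:=\frac2N(g+a-f_t)^2-(p-1)aS-2Kg .$$
On the set $\{F>0\}$ we have $g+a-f_t\gs\frac1\alpha F+\big(1-\frac1\alpha\big)g\gs cS$. Hence, by \eqref{abound},
\begin{equation}\label{H}
H\gs c_1S^2-Cr^{-2}S\qquad\text{on }\ \{F>0\}\cap Q_{2r}(z_0).
\end{equation}

Let $\zeta$ be given by Lemma \ref{lem-cut}, and put $G:=\zeta^2F$. By Lemma \ref{lem-chain},
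$$\Box G\gs H':=\zeta^2H+F\,\Box(\zeta^2)+4\zeta\ip{\nabla\zeta}{\nabla F},$$
and $|\Box(\zeta^2)|\ls Cr^{-2}+Cr^{-1}\zeta g^{1/2}$. On $\{G>0\}$ we have $0<F\ls S$, $g\ls S$ and
$$4\zeta\ip{\nabla\zeta}{\nabla F}=\frac4\zeta\ip{\nabla\zeta}{\nabla G}-8F|\nabla\zeta|^2.$$
Therefore, on this set, \eqref{H} and Young's inequality give
$$H'-\frac4\zeta\ip{\nabla\zeta}{\nabla G}\gs c_1\zeta^2S^2-\frac C{r^2}S-\frac Cr\,\zeta S^{3/2}\gs S\Big(\frac{c_1}2G-\frac{C_1}{r^2}\Big).$$
The right-hand side is nonnegative where $G>\kappa:=2C_1/(c_1r^2)$.

Let $Z:=(G-\kappa)_+$, and take $\phi=Z(\cdot,t)$ in \eqref{weak} for the inequality $\Box G\gs H'$. For almost every $t$,
\begin{align*}
\int\big(|\nabla Z|^2+ZZ_t\big)u^2d\mu&\ls-\int_{\{Z>0\}}\frac{4Z}\zeta\ip{\nabla\zeta}{\nabla Z}\,u^2d\mu\\
&\ls\int|\nabla Z|^2u^2d\mu+4\int_{\{Z>0\}}\frac{|\nabla\zeta|^2}{\zeta^2}Z^2u^2d\mu .
\end{align*}
The functions $F$ and $f_t$ are bounded on the support of $\zeta$. In particular, $\zeta^{-2}\ls F/\kappa$ is bounded on $\{Z>0\}$. So the absolutely continuous function $m(t):=\int Z^2u^2d\mu$ satisfies
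$$m'(t)=2\int\big(ZZ_t+f_tZ^2\big)u^2d\mu\ls A\,m(t)$$
with a finite constant $A$, which may depend on $u$ and $r$. Since $m$ vanishes near the initial time of $Q_{2r}(z_0)$, Gronwall's lemma gives $m\equiv0$. Thus $G\ls\kappa$ almost everywhere, and so $F\ls Cr^{-2}$ almost everywhere on $Q_r(z_0)$. Together with \eqref{abound}, this proves \eqref{ly}.
\end{proof}

\end{document}
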